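# Tight Correlation Bounds for Threshold Circuits with Few Wires

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to polylogarithmic factors, the largest correlation between Parity on $n$ bits and a depth-$d$ threshold circuit with $cn$ wires. For every fixed $d\ge2$ and every $c\ge1$ it is $\min\{1,c^{\alpha_d}/\sqrt n\}$, where $\alpha_d=1,3,8,20,\dots$ is the sum of the first $d-1$ Pell numbers. This is the optimal form of the Parity bound of Chen, Santhanam and Srinivasan.

For the Generalized Andreev function we prove correlation $\exp(-n^{\Omega(1)})$ at considerably larger sizes: almost $n^{5/2}$, $n^{3/2}$, $n^{5/4}$ and $n^{9/8}$ wires at depths $2$, $3$, $4$ and $5$. We also prove the conjecture of the same authors that depth-$d$ circuits with $k$ threshold gates have noise sensitivity $O(k^{d-1}\sqrt p)$.

The main tool is a restriction lemma that treats many threshold functions at once and fails with exponentially small probability. Its proof combines a bound on the number of vertices of a section of the cube, a multidimensional anticoncentration inequality, and point location.

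## 1 Introduction

For threshold circuits of general constant depth $d$, the known lower bounds on the number of wires have the form $n^{1+2^{-\Theta(d)}}$. The base of this exponential matters. Chen and Tell [CT19] showed that bounds of $n^{1+b^{-d}}$ for every $b>1$, for suitable $\mathsf{NC}^1$-complete problems, would separate $\mathsf{TC}^0$ from $\mathsf{NC}^1$.

Chen, Santhanam and Srinivasan [CSS18] proved the first average-case bounds of this form. Their main theorem concerns depth-$d$ circuits with $n^{1+\varepsilon_d}$ wires. It bounds the correlation with Parity by $O(n^{-\varepsilon_d})$, and the correlation with the Generalized Andreev function by $\exp(-n^{\Omega(\varepsilon_d)})$. Here $\varepsilon_d=B^{-(2d-1)}$ for an unspecified large constant $B$. This leaves open both how many wires can be allowed and how small the correlation really is.

Our first result answers both questions for Parity. Define the Pell numbers by $P_0=0$, $P_1=1$ and $P_{j+1}=2P_j+P_{j-1}$, and put
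$$\alpha_d=P_1+\dots+P_{d-1},\qquad\text{so that}\qquad 2\alpha_d+1=P_d+P_{d-1}.\tag{1}$$
Thus $\alpha_1=0$ and $\alpha_d=\Theta((1+\sqrt2)^d)$.

**Theorem 1.1.** *For every $d\ge2$ there is a constant $K_d$ such that the following holds for all large $n$ and all $c\ge1$. The largest correlation $\Gamma$ between Parity on $n$ bits and a depth-$d$ threshold circuit with at most $cn$ wires satisfies*
$$(\log n)^{-K_d}\min\Big\{1,\frac{c^{\alpha_d}}{\sqrt n}\Big\}\ \le\ \Gamma\ \le\ (\log n)^{K_d}\min\Big\{1,\frac{c^{\alpha_d}}{\sqrt n}\Big\}.$$
*Moreover, $O(n^{1+1/(2\alpha_d)}\log n)$ wires suffice to compute Parity on a $1-n^{-2}$ fraction of inputs.*

So for $0\le\varepsilon\le1/(2\alpha_d)$, the optimal correlation with $n^{1+\varepsilon}$ wires is $n^{-1/2+\alpha_d\varepsilon+o(1)}$. Theorem 1.1 is proved in Sections 4.2 and 4.3.

For the Generalized Andreev function we obtain exponentially small correlation well beyond the size at which Parity becomes easy. Put $\eta_2=3/2$, and $\eta_d=1/(2\alpha_{d-2}+2)$ for $d\ge3$.

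**Theorem 1.2.** *Let $d\ge2$ and $0<\varepsilon<\eta_d$. For every sufficiently small constant $\gamma>0$, the Generalized Andreev function with parameter $\gamma$ has correlation at most $\exp(-n^{\Omega(1)})$ with every depth-$d$ threshold circuit that has at most $n^{1+\varepsilon}$ wires.*

Theorem 1.2 is proved in Section 4.4. The table lists the exponents $\varepsilon$ in $n^{1+\varepsilon}$.

| depth $d$ | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|
| Parity, average case (Theorem 1.1, optimal) | 1/2 | 1/6 | 1/16 | 1/40 | 1/98 |
| Generalized Andreev, average case (Theorem 1.2) | 3/2 | 1/2 | 1/4 | 1/8 | 1/18 |
| Parity, worst-case lower bound [ZL26] | 1 | 1/3 | 1/7 | 1/15 | 1/31 |

We do not know whether $\eta_d$ is optimal, and we have not tried to optimize $K_d$.

Our last result concerns gates. It proves the bound conjectured in a remark in [CSS18, Section 3].

**Theorem 1.3.** *A depth-$d$ circuit with at most $k$ threshold gates has noise sensitivity $\mathrm{NS}_p\le3k^{d-1}\sqrt p$ for all $0<p\le1/2$. Its correlation with Parity is at most $2k^{d-1}/\sqrt n$.*

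Theorem 1.3 is proved in Section 3.

### 1.1 Related work

**Wire complexity.** Paturi and Saks [PS94] compute Parity exactly with $n^{1+O(\varphi^{-d})}$ wires, where $\varphi$ is the golden ratio. Impagliazzo, Paturi and Saks [IPS97] proved that exact computation needs $\Omega_d(n^{1+1/(2\alpha_d)})$ wires. The Pell recurrence in our depth reduction is theirs.

Zhou and Li [ZL26] recently improved the worst-case exponent to $1/(2^{d-1}-1)$, using non-uniform restrictions. They also observed that uniform restrictions lead to the recurrence of [IPS97]. Theorem 1.1 shows that their improvement cannot extend to the average case. Together, the two results separate the worst-case and average-case wire complexity of Parity at every depth $d\ge2$. For $d\le9$, the exponent in Theorem 1.2 exceeds even their worst-case exponent.

For the average case, the threshold $n^{3/2}$ for Parity at depth two is due to [CSS18] and to Kane and Williams [KW16]. The latter also proved a depth-two bound of about $\delta^3n^{5/2}$ wires for computing Andreev's function with advantage $\delta$. Theorem 1.2 reaches the same exponent with exponentially small advantage. Larger depth-two bounds are known for functions in $\mathsf E^{\mathsf{NP}}$ [CTW26, Nag26], whereas our functions are in $\mathsf P$.

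Kabanets, Kane and Lu [KKL17] proved a nearly optimal restriction lemma for a single gate, and extended the results of [CSS18] to polynomial threshold gates. Hatami, Hoza, Tal and Tell obtained pseudorandom generators [HHTT21] and average-case hard functions in $\mathsf{AC}^0$ [HHTT23]. For general depth, these papers handle $n^{1+2^{-O(d)}}$ wires.

**Gate complexity.** Siu, Roychowdhury and Kailath [SRK94] approximate Parity with $O(n^{1/(2(d-1))})$ gates. This is matched in [CSS18] through the bound $\mathrm{NS}_{p^{d-1}q}=O(k\sqrt p+\sqrt q)$. The method of Gopalan and Servedio [GS10] gives $\mathrm{NS}_p=O(k2^k\sqrt p)$. Theorem 1.3 combines the dependence on $k$ of the first bound with the dependence on $p$ of the second.

### 1.2 Proof techniques

As in [IPS97, CSS18], we remove one layer at a time. Suppose each variable feeds at most $\Delta$ gates. A restriction with $*$-probability $p\approx\Delta^{-2}$ leaves each bottom gate undetermined with probability about $\sqrt p$. Tracking the fan-out of the surviving variables then gives the Pell recurrence.

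The difficulty is the failure probability. Many gates of large fan-in may compute almost the same linear form, and then they all survive together with probability about $\sqrt p$. This is much larger than the correlation we want to prove. One remedy is to branch on the values of these gates, as in [CSS18, HHTT21], but paying for all their possible values loses in the exponent.

Our main structural lemma (Lemma 4.2) avoids this loss. It cuts the restricted cube into few cells so that, on each cell, all but about a $\sqrt p$ fraction of the gates are determined. It rests on the fact that $D$ gates are unlikely to be undetermined in $D$ independent directions: the probability is about $p^{D/2}$. We prove this by adapting McMullen's argument for the Upper Bound Theorem [McM70] to sections of the cube, and applying a Fourier comparison in the style of Esseen and Halász [Hal77]. The cells are built by point location. That step borrows the leave-one-out argument of Kane, Lovett, Moran and Zhang [KLMZ17] and the simplicial cells of Meiser [Mei93].

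Few cells are not enough for Parity, since a few adaptive threshold queries can compute it. We therefore also control the edge boundary of the sets on which we condition. For this we use a variant of Kane's argument for intersections of halfspaces [Kan14]. The same idea gives Theorem 1.3.

## 2 Preliminaries

Logarithms are to base 2, and $\|\cdot\|$ is the Euclidean norm. Implied constants may depend on $d$, $\varepsilon$ and $\gamma$.

### 2.1 Basic Boolean function definitions

We work on $\{-1,1\}^n$ with the uniform measure $\mu$. Write $\mathrm{Par}(x)=\prod_ix_i$ and $\mathrm{Corr}(f,g)=|\mathbb E[fg]|$. Let $x^i$ be $x$ with coordinate $i$ flipped. For every real function $u$,
$$\mathbb E[x_iu(x)]=\tfrac12\mathbb E\big[x_i(u(x)-u(x^i))\big],\qquad|\mathbb E[u\cdot\mathrm{Par}]|\le\tfrac12\mathbb E|u(x)-u(x^i)|.\tag{2}$$

The average sensitivity of a Boolean function $f$ is $\mathrm{AS}(f)=\sum_i\Pr[f(x)\ne f(x^i)]$. Its noise sensitivity $\mathrm{NS}_p(f)$ is the probability that $f$ changes when each bit of a uniform $x$ is flipped independently with probability $p$.

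A restriction $\rho\sim\mathcal R_p$ puts each variable in the *live set* $I$ independently with probability $p$, and fixes the other variables uniformly. If $x$ is uniform in the subcube of $\rho$, then $x$ is uniform in the whole cube and independent of $I$.

### 2.2 Threshold functions and circuits

A linear threshold function (LTF) is $h=\mathrm{sgn}(L)$, where $L(x)=\langle w,x\rangle-\theta$ and $\mathrm{sgn}(0)=-1$. Its support is $\{i:w_i\ne0\}$. We write $L_h$, $w^h$ and $S_h$ for the form, weight vector and support of $h$, and $w_J$ for the part of $w$ indexed by $J$. A *halfspace* is a subset of the cube defined by one strict or weak linear inequality.

Threshold circuits have arbitrary real weights, and wires may skip layers. "Depth $d$" means depth at most $d$. We always merge parallel wires, delete wires of weight zero, absorb constant gates, and delete gates with no path to the output. A *bottom gate* is a non-output gate whose inputs are all variables.

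**Fact 2.1** ([RSO94]). *Given $s$ Boolean functions on $k$ variables, there are $2^{O(ks)}$ distinct threshold functions of them. Hence there are $2^{O(k^2)}$ halfspaces on $k$ variables, and circuits with $s$ wires on $k$ variables compute $2^{O(s(k+\log s))}$ distinct functions.*

For a set $A$, write $b_i(A)=\Pr[x\in A,\ x^i\notin A]$.

**Lemma 2.2** (Sensitivity inside a set). *For every set $A$ and every LTF $h$ with support $S$,*
$$\sum_i\Pr[x,x^i\in A,\ h(x)\ne h(x^i)]\le2\sum_{i\in S}b_i(A)+2\mu(A)\sqrt{|S|}.$$

*Proof.* Assume $S\neq\emptyset$. After negating variables, assume also that the weights are nonnegative. Put $k=|S|$, $b=\sum_{i\in S}b_i(A)$ and $\sigma=\sum_{i\in S}x_i$.

Apply the first identity in (2) to $u=1_Ah$. A pair $x,x^i$ inside $A$ contributes $1$ if $h$ changes and $0$ otherwise. Pairs with exactly one point in $A$ contribute at most $b_i(A)$ in absolute value. So the left side is at most $b+\mathbb E[1_A|\sigma|]$.

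Now apply the identity to $u=1_A\phi(\sigma/\sqrt k)$, where $\phi$ truncates its argument to $[-1,1]$. A pair inside $A$ contributes at most $1/\sqrt k$, so $\mathbb E[u\sigma]\le b+\mu(A)\sqrt k$. Since $|\sigma|\le\sigma\phi(\sigma/\sqrt k)+\sqrt k$, the lemma follows. ∎

### 2.3 The Generalized Andreev function

Fix $\gamma\in(0,1)$, and let $k=\lceil n^\gamma\rceil$ and $r=\Theta(k)$. The function, which comes from [KR13, CKKSZ15], is
$$F(a,x)=\mathrm{Enc}(a)_{\mathrm{Ext}(x)},\qquad a\in\{-1,1\}^{4n},\ x\in\{-1,1\}^n.$$
We use only the following two properties.

- On every subcube of dimension $k$, the output of $\mathrm{Ext}:\{-1,1\}^n\to[2^r]$ is within total variation distance $\zeta=2^{-k^{\Omega(1)}}$ of uniform.
- For some $\beta=2^{-\Omega(r)}$, every $y\in\{-1,1\}^{2^r}$ has correlation at least $\beta$ with $\mathrm{Enc}(a)\in\{-1,1\}^{2^r}$ for at most $2^{O(r)}$ messages $a$.

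The extractor of [Rao09] and the code in [CKKSZ15, Theorem 6.4] have these properties and put $F$ in $\mathsf P$. This is the function used in [CSS18].

The next lemma is a counting version of an argument in [CKKSZ15]. We identify each subcube of dimension $k$ with $\{-1,1\}^k$.

**Lemma 2.3.** *There is $\nu>0$ such that the following holds for large $n$. Let $\mathcal G$ be a family of at most $2^n$ functions $\{-1,1\}^k\to[-1,1]$. For all but a $2^{-n}$ fraction of $a$, every subcube $Q$ of dimension $k$ and every $g\in\mathcal G$ satisfy $|\mathbb E_{x\in Q}[g(x)F(a,x)]|\le\exp(-n^\nu)$.*

*Proof.* Fix $Q$ and $g$. Put $\phi(z)=\mathbb E_{x\in Q}[g(x)\mid\mathrm{Ext}(x)=z]$, or $0$ if this is undefined. The expectation in the lemma is within $2\zeta$ of $\mathbb E_z[\phi(z)\mathrm{Enc}(a)_z]$, where $z$ is uniform.

Round $\phi$ to a vector $y$ of independent signs with mean $\phi$. For each $a$, Chebyshev's inequality shows that with probability at least $3/4$ this changes the last expectation by at most $2^{1-r/2}$. Hence at most $2^{O(r)}$ messages give a value of at least $2\zeta+\beta+2^{1-r/2}$ in absolute value. A union bound over $Q$ and $g$ excludes at most $3^n2^n2^{O(r)}\le2^{3n}$ messages. ∎

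### 2.4 Concentration bounds

For uniform signs $x$, Hoeffding's inequality gives $\Pr[|\langle w,x\rangle|>T\|w\|]\le2e^{-T^2/2}$. Khintchine's inequality gives $(\mathbb E|\langle w,x\rangle|^q)^{1/q}\le\sqrt q\,\|w\|$ for $q\ge2$.

A binomial variable $X$ satisfies $\Pr[X<(1-\delta)\mathbb EX]\le e^{-\delta^2\mathbb EX/2}$. It also satisfies $\Pr[X\ge a]\le2^{-a}$ whenever $a\ge6\,\mathbb EX$.

## 3 Correlation bounds against circuits with few gates

We begin with the gate bound, which shows in a simple setting how boundaries grow from one layer to the next.

**Theorem 3.1.** *Let $C$ have $k_j$ threshold gates in layer $j$, with $k_d=1$. Each gate may read variables and gates in lower layers. Then $\mathrm{AS}(C)\le2\sqrt n\prod_{j<d}(1+k_j)$.*

*Proof.* Let $B_j$ be the expected number of $i$ such that flipping $x_i$ changes some gate in layers $1,\dots,j$. Thus $B_0=0$.

Fix a gate $g$ in layer $j+1$, and negate variables so that its weights on variables are nonnegative. By (2),
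$$\sum_i\tfrac12\mathbb E[x_i(g(x)-g(x^i))]=\mathbb E\Big[g\sum_ix_i\Big]\le\sqrt n.$$
If flipping $x_i$ changes no gate in a lower layer, then $\frac12x_i(g(x)-g(x^i))$ is the indicator that $g$ changes. Otherwise it is at least $-1$. So the expected number of $i$ that change $g$ but no lower gate is at most $\sqrt n+B_j$.

Summing over the layer gives $B_{j+1}+\sqrt n\le(1+k_{j+1})(B_j+\sqrt n)$. Finally, $\mathrm{AS}(C)\le B_d$. ∎

*Proof of Theorem 1.3.* We have $1+k_j\le k$ for $j<d$, and (2) gives $\mathrm{Corr}(C,\mathrm{Par})\le\mathrm{AS}(C)/n$.

For noise sensitivity we use Peres' reduction [O'D14, Theorem 5.35]. Suppose a class is closed under negating and identifying variables, and its $m$-variable members have average sensitivity at most $A(m)$. Then its members satisfy $\mathrm{NS}_p\le A(m)/m$ for $m=\lfloor1/p\rfloor$. Take $A(m)=2k^{d-1}\sqrt m$. ∎

## 4 Correlation bounds against circuits with few wires

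We first state two lemmas, which are proved in Section 5.

**Lemma 4.1** (Joint anticoncentration). *There is an absolute constant $C_0$ with the following property. Let $L_1,\dots,L_D$ be affine forms with weight vectors $w^1,\dots,w^D$, and let $T\ge1$ and $0<p\le1$. Let $I$ be the live set of $\rho\sim\mathcal R_p$, and let $x$ be uniform and independent of $I$. Write $\delta_r$ for the distance from $w^r_I$ to the span of the other vectors $w^s_I$. Then*
$$\Pr\big[\delta_r>0\text{ and }|L_r(x)|\le T\delta_r\text{ for all }r\big]\le(C_0TD^{11}\sqrt p)^D.$$

**Lemma 4.2** (Main structural lemma). *Let $t$ be an integer larger than an absolute constant, and let $0<p\le1$. Let $h_1,\dots,h_m$ be LTFs with positive integer costs of total $W\le2^t$. To every restriction $\rho$ one can attach at most $\exp(t^7)$ disjoint sets, called cells, with the following properties.*

1. *Each cell is the intersection of the subcube of $\rho$ with at most $t^4$ halfspaces.*
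2. *Each cell predicts a constant value for every $h_j$ outside a set of total cost at most $t^{14}\sqrt p\,W$.*
3. *Let $\rho\sim\mathcal R_p$ and let $x$ be uniform in its subcube. With probability at least $1-2^{-t}$, the point $x$ lies in a cell, and all predictions of that cell are correct at $x$.*

Call a form $L$ *$T$-active at $(x,J)$* if $w_J\ne0$ and $|L(x)|\le T\|w_J\|$. This property is preserved when $J$ grows.

**Corollary 4.3.** *Let $L$ have support $S$, and let $T,p,x,I$ be as in Lemma 4.1.*

1. *$L$ is $T$-active at $(x,I)$ with probability at most $C_0T\sqrt p$.*
2. *Let $Z=|I\cap S|$ if $|I\cap S|\ge2$ and $L$ is $T$-active at $(x,I)$, and let $Z=0$ otherwise. Then $\mathbb EZ\le3C_0Tp^{3/2}|S|$.*

*Proof.* Item 1 is the case $D=1$ of Lemma 4.1.

For item 2, every $j\in I\cap S$, except one with largest $|w_j|$, satisfies $\|w_I\|\le\sqrt2\|w_{I\setminus\{j\}}\|$. So $Z$ is at most twice the number of $j\in I\cap S$ for which $L$ is $\sqrt2T$-active at $(x,I\setminus\{j\})$. For each $j$, condition on $x_j$ and on the event $j\in I$, and apply item 1 to the other variables. ∎

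### 4.1 Depth reduction

**Definition 4.4** (Decompositions). A *piece* is a triple $(A,Q,C')$, where $Q$ is a subcube, $A\subseteq Q$, and $C'$ is a threshold circuit on the free variables of $Q$. A *decomposition* is a family of pieces whose sets $A$ are disjoint. The subcubes $Q$ may overlap. We measure a decomposition in three ways.

- Its *error* for $C$ is the measure of the points that lie in no set $A$, or whose piece has $C'(x)\ne C(x)$.
- Its *volume* is $\sum\mu(Q)$.
- Its *boundary* is $\sum\partial(A,Q)$, where $\partial(A,Q)$ is the average of $b_i(A)$ over the free variables $i$ of $Q$.

Throughout this subsection, $W$ is a fixed bound. A *$(\Delta,d)$-circuit* has depth $d$, at most $\Delta$ wires leaving each variable, and at most $W$ wires leaving gates.

**Lemma 4.5** (Depth reduction). *Let $t$ be a sufficiently large integer. Let $C$ be a $(\Delta,d)$-circuit on $N$ variables, where $d\ge2$, $\Delta\ge1$, $N\le W\le2^t$ and $\Delta N\le2^t$. Put*
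$$p=\Delta^{-2}t^{-34},\qquad N'=\lfloor pN/4\rfloor,\qquad\Delta'=t^{18}\Delta W/N,$$
*and assume $pN\ge t^3$. There is a random decomposition of $\{-1,1\}^N$ with the following properties.*

1. *In each piece, $Q$ has dimension $N'$, $C'$ is a $(\Delta',d-1)$-circuit, and $A$ is the intersection of $Q$ with at most $\Delta t^2$ halfspaces.*
2. *The volume is at most $\exp(t^7)$.*
3. *The expected error for $C$ is at most $2^{3-t}$.*
4. *For every $B\subseteq\{-1,1\}^N$,*
$$\mathbb E\sum_{\text{pieces}}\partial(B\cap A,Q)\le15\Delta\,\partial(B,\{-1,1\}^N)+10\Delta t\,\mu(B)/\sqrt N.$$

**Proof idea.** Bottom gates of large fan-in are few, and Lemma 4.2 gives a short list of their likely values. The remaining bottom gates are simplified by querying variables. If too many variables are queried, then many tuples of gates are active on disjoint sets of variables. A $t$-th moment calculation shows that this is unlikely.

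*Proof.* Sample $\rho\sim\mathcal R_p$ with live set $I$, and let $x$ be uniform in its subcube. Call a bottom gate *wide* if its fan-in exceeds $N/t^2$, and *narrow* otherwise. There are at most $2^t$ bottom gates, and at most $\Delta t^2$ of them are wide.

**Phase 1.** Apply Lemma 4.2 to the wide gates with unit costs. Since $t^{14}\sqrt p\cdot\Delta t^2<1$, every cell predicts all of them. We keep only the resulting list of at most $\exp(t^7)$ value patterns. The pattern of the wide gates at $x$ is missing from this list with probability at most $2^{-t}$.

**Phase 2.** We build a decision tree inside the subcube of $\rho$. Start with $J=I$, the set of unqueried live variables, and process the narrow gates in a fixed order. For a gate $h$, put $J_h=J\cap S_h$ and write $L_h(x)=\ell_h+\langle w^h_{J_h},x_{J_h}\rangle$. The number $\ell_h$ is known at this point.

- (a) If $|J_h|\le1$, replace $h$ by the constant or literal that it computes.
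- (b) If $|J_h|\ge2$ and $|\ell_h|>t\|w^h_{J_h}\|$, replace $h$ by $\mathrm{sgn}(\ell_h)$.
- (c) Otherwise, query all variables in $J_h$, remove them from $J$, and replace $h$ by its value.

**Phase 3.** The *load* of $i\in J$ is the total fan-out of the gates that were replaced by $\pm x_i$. Call $i$ *heavy* if its load exceeds $\Delta'/2$. Query all heavy variables. If fewer than $N'$ live variables remain, discard the leaf. Otherwise query further variables until exactly $N'$ remain.

We form one piece for each retained leaf $Q$ and each pattern in the list. Its set $A$ consists of the points of $Q$ at which the wide gates have that pattern. Its circuit substitutes the pattern for the wide gates and makes the replacements of Phase 2. Each variable now has fan-out at most $\Delta+\Delta'/2\le\Delta'$. Items 1 and 2 follow.

**The error.** By Section 2.4, each of the following events fails with probability at most $2^{-t}$:

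- $\mathcal E_1$: every narrow gate satisfies $|\langle w^h_{J_h},x_{J_h}\rangle|\le t\|w^h_{J_h}\|$ when it is processed.
- $\mathcal E_2$: $|I|\ge3pN/4$.
- $\mathcal E_3$: every narrow gate satisfies $|I\cap S_h|\le pN/(8t)$.

For $\mathcal E_1$ we use that $x_J$ is uniform given the earlier queries. On $\mathcal E_1$, all replacements in case (b) are correct, and every gate in case (c) is $2t$-active at $(x,J_h)$.

For a tuple $(h_1,\dots,h_t)$ of gates, put $S'_r=S_{h_r}\setminus\bigcup_{q<r}S_{h_q}$. Conditioned on $x$ and $I$ over $\bigcup_{q<r}S_{h_q}$, the form $L_{h_r}$ is an affine form in the fresh variables $S'_r$. So Corollary 4.3 can be applied to $h_1,\dots,h_t$ in turn, and the resulting bounds multiply.

*Variables queried in Phase 2.* Let $Z_h=|J_h|$ in case (c), and $Z_h=0$ otherwise. Suppose that $h_1<\dots<h_t$ all fall in case (c). Then $J_{h_r}\subseteq I\cap S'_r$, because the live variables of the earlier gates have been queried. On $\mathcal E_1$, therefore, $Z_{h_r}$ is at most the variable $Z$ of Corollary 4.3 for the variables $S'_r$, with $T=2t$. It follows that
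$$\mathbb E\Big[1_{\mathcal E_1}\,t!\sum_{h_1<\dots<h_t}\prod_rZ_{h_r}\Big]\le(6C_0tp^{3/2}\Delta N)^t.$$
If $\mathcal E_3$ holds and $\sum_hZ_h>pN/4$, then choosing $t$ distinct gates one at a time gives $t!\sum\prod_rZ_{h_r}\ge(pN/8)^t$. By Markov's inequality,
$$\Pr\Big[\mathcal E_1,\ \mathcal E_3,\ \sum_hZ_h>pN/4\Big]\le(48C_0t\Delta\sqrt p)^t\le2^{-t}.$$

*Heavy variables.* Give each ordered $t$-tuple of narrow gates a mass equal to the product of their fan-outs. Call the tuple a *witness* if $L_{h_r}$ is $2$-active at $(x,I\cap S'_r)$ for every $r$. The expected total mass of witnesses is at most $(2C_0\sqrt p\,W)^t$.

Suppose that $h_1,\dots,h_t$ were replaced by literals of distinct heavy variables $i_1,\dots,i_t$. These variables stayed in $J$ throughout Phase 2, so $i_r\notin S_{h_q}$ for $q\ne r$. Flipping $x_{i_r}$ changes $h_r$, so $|L_{h_r}(x)|\le2|w^{h_r}_{i_r}|$. Hence the tuple is a witness.

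If there are more than $pN/4$ heavy variables, such tuples have total mass at least $(\Delta'pN/16)^t$. By Markov's inequality, this has probability at most $(32C_0/t)^t\le2^{-t}$.

Outside these six failure events, at least $pN/4$ variables survive, $x$ lies in a piece, and its circuit agrees with $C$ at $x$. This proves item 3.

**The boundary.** Suppose that $x\in B\cap A$, that $i$ is free in $Q$, and that $x^i\notin B\cap A$. Then $i\in I$. Moreover, either $x^i\notin B$, or $x^i\in B$ and some wide gate changes. This last alternative and the one before it do not depend on $I$. Since $p/N'\le5/N$, the expectation in item 4 is at most
$$\frac5N\Big(\sum_ib_i(B)+\sum_{h\text{ wide}}\sum_i\Pr[x,x^i\in B,\ h(x)\ne h(x^i)]\Big).$$
Now apply Lemma 2.2. Each variable belongs to at most $\Delta$ supports, and
$$\sum_{h\text{ wide}}\sqrt{|S_h|}\le\frac{\Delta N}{\sqrt{N/t^2}}=\Delta t\sqrt N.$$
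This gives item 4. ∎

**Proposition 4.6** (Removing $\ell$ layers). *For every $d$ there is a constant $K$ with the following property. Let $C$ be a depth-$d$ circuit on $n$ variables with at most $W=cn$ wires, where $c\ge1$. Let $0\le\ell<d$, and let $t\ge\max\{K,\log(2W)\}$ be an integer with $c^{2\alpha_{\ell+1}}t^K\le n$. Put $\Delta=c^{P_{\ell+1}}t^K$.*

*Then there are an integer $N\ge n/(c^{2\alpha_{\ell+1}}t^K)$ and a random decomposition with the following properties.*

1. *In each piece, $Q$ has dimension $N$, $C'$ is a $(\Delta,d-\ell)$-circuit, and $A$ is the intersection of $Q$ with at most $\Delta$ halfspaces.*
2. *The volume is at most $\exp(t^K)$.*
3. *The expected error for $C$ is at most $2^{1-t/2}$, and the expected boundary is at most $1/\sqrt N$.*

*Proof.* Query the $\lfloor n/2\rfloor$ variables of largest fan-out. This gives a decomposition with $A=Q$ in every piece. It has dimension $N_0=\lceil n/2\rceil$, fan-out at most $\Delta_0=2c$, volume $1$, and no error or boundary.

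For $j=0,\dots,\ell-1$, apply Lemma 4.5 with parameter $t_j=t^{8^j}$ inside the subcube of each current piece. Intersect each new set with the old set of that piece. The parameters satisfy
$$N_{j+1}=\Big\lfloor\frac{N_j}{4\Delta_j^2t_j^{34}}\Big\rfloor,\qquad\Delta_{j+1}=\frac{t_j^{18}\Delta_jW}{N_j}.$$
By induction, up to factors $t^{\pm O(1)}$,
$$N_j=n/c^{2\alpha_{j+1}},\qquad\Delta_j=c^{P_{j+1}}.$$
The inductive step uses $\alpha_{j+2}=\alpha_{j+1}+P_{j+1}$ and $P_{j+1}+1+2\alpha_{j+1}=P_{j+2}$, which follows from (1). Also $\Delta_jN_j\le2W$ for every $j$. So the hypotheses of Lemma 4.5 hold in every round if $K$ is large enough, and items 1 and 2 follow.

Before round $j$ the volume is at most $\exp(\sum_{i<j}t_i^7)\le2^{t_j/4}$. The round therefore adds expected error at most $2^{t_j/4}2^{3-t_j}\le2^{-t_j/2}$. These errors sum to at most $2^{1-t/2}$.

Let $\beta_j$ be the expected boundary after $j$ rounds. Apply item 4 of Lemma 4.5 with $B$ the old set of a piece, multiply by the measure of its subcube, and sum over pieces. The old sets are disjoint, so
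$$\beta_{j+1}\le15\Delta_j\beta_j+10\Delta_jt_j/\sqrt{N_j}.$$
If $\beta_j\sqrt{N_j}\le1$, this gives $\beta_{j+1}\sqrt{N_{j+1}}\le(15+10t_j)/(2t_j^{17})\le1$. ∎

### 4.2 The correlation bound for Parity

*Proof of the upper bound in Theorem 1.1.* Put $t=\lceil4\log n\rceil$. We may assume $c^{2\alpha_d}t^K\le n$, since otherwise the bound is trivial. Apply Proposition 4.6 with $\ell=d-1$.

The circuit in each piece is now a single LTF $h$. Average the second part of (2) over the free variables of $Q$, and apply Lemma 2.2 inside $Q$. This gives
$$|\mathbb E[1_A\,h\,\mathrm{Par}]|\le3\,\partial(A,Q)+2\mu(A)/\sqrt N.$$
Sum over pieces, add twice the error, and take expectations:
$$\mathrm{Corr}(C,\mathrm{Par})\le\frac5{\sqrt N}+2^{2-t/2}\le\frac{5t^{K/2}c^{\alpha_d}}{\sqrt n}+\frac4{n^2}.\qquad∎$$

### 4.3 A matching construction

We use the block construction of [PS94]. As in [SRK94, KW16], we keep only the thresholds near the mean of each block.

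*Proof of the remaining claims in Theorem 1.1.* On $m$ bits, a threshold function of the Hamming weight achieves correlation
$$2^{1-m}\binom{m-1}{\lfloor(m-1)/2\rfloor}=\Omega(1/\sqrt m)\tag{3}$$
with Parity. This follows from $\sum_{j\le r}(-1)^j\binom mj=(-1)^r\binom{m-1}r$.

Fix an integer $1\le b\le\lceil n^{1/(2\alpha_d)}\rceil$. The *values* at level $0$ are the variables. For $j=1,\dots,d-1$, split the values at level $j-1$ into as few groups of size at most $b^{2P_j}$ as possible. The values at level $j$ are the products of these groups. Their number is
$$n_j=\lceil n/b^{2\alpha_{j+1}}\rceil=O(n/b^{2\alpha_{j+1}}).$$

The values at any one level are independent uniform signs. So with probability at least $1-n^{-2}$, every group at every level $j$ has a sum $s$ with $|s|\le b^{P_j}\sqrt{8\ln n}$. On this range, the product of the group is an affine combination of $g_j=O(b^{P_j}\sqrt{\log n})$ functions $\mathrm{sgn}(s-\theta)$. These functions form layer $j$ of the circuit. Each is a single gate, because $s$ is represented by an affine combination of gates in layer $j-1$.

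Put $n_0=n$ and $g_0=1$. By (1), the number of wires entering layer $j$ is at most
$$n_{j-1}g_{j-1}g_j=O\big(nb^{P_{j-1}+P_j-2\alpha_j}\log n\big)=O(nb\log n).$$
The output gate applies the function in (3) to the values at level $d-1$. It has $n_{d-1}g_{d-1}=O(n\sqrt{\log n})$ wires. The circuit therefore has $O(nb\log n)$ wires and correlation $\Omega(\min\{1,b^{\alpha_d}/\sqrt n\})$ with Parity.

Choose $b$ as large as the budget of $cn$ wires allows. If even $b=1$ is too expensive, then $c=O(\log n)$, and the single gate in (3) suffices. Finally, $b=\lceil n^{1/(2\alpha_d)}\rceil$ gives $n_{d-1}=1$, and then the circuit computes Parity with error at most $n^{-2}$. ∎

### 4.4 Exponentially small correlation for the Generalized Andreev function

**Proof overview.** We stop removing layers when three remain. One more application of Lemma 4.2, with fan-outs as costs, then leaves a circuit with a sublinear number of wires. There are few enough such circuits for Lemma 2.3 to apply.

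*Proof of Theorem 1.2.* Let $k=\lceil n^\gamma\rceil$. Let $\mathcal G$ consist of the functions $1_AC'$ on $k$ variables, where $A$ is an intersection of at most $n^{1-3\gamma}$ halfspaces and $C'$ has at most $n^{1-3\gamma}$ wires. By Fact 2.1, $|\mathcal G|\le2^n$. Let $\nu$ be given by Lemma 2.3, and put $t=\lceil n^\tau\rceil$. The constant $\tau>0$ is chosen last and is sufficiently small.

For each $a$, we will find a decomposition for $C_a=C(a,\cdot)$ with three properties:

- its subcubes have dimension $k$, and each function $1_AC'$ lies in $\mathcal G$;
- its volume is at most $\exp(t^{O(1)})$;
- its error is at most $2^{-\Omega(t)}$.

Lemma 2.3 then gives
$$\mathrm{Corr}(C,F)\le2^{-n}+2^{-\Omega(t)}+\exp(t^{O(1)}-n^\nu)\le\exp(-n^{\Omega(1)}).$$
It is enough to construct a random decomposition whose expected error satisfies the stated bound.

**The case $d\ge3$.** Put $c=n^\varepsilon$, $W=cn$ and $\sigma=1-(2\alpha_{d-2}+2)\varepsilon>0$. Assume $\gamma\le\sigma/10$. Apply Proposition 4.6 with $\ell=d-3$. Since $P_{d-2}\le2\alpha_{d-2}+1$, we obtain circuits of depth three with
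$$N\ge c^2n^\sigma/t^K,\qquad\Delta\le n^{1-\sigma}t^K.$$

In each piece, apply Lemma 4.2 to the bottom gates, with fan-outs as costs, $p=2k/N$, and parameter $t'=t^{K+1}$. The unpredicted gates have total fan-out at most
$$R=(t')^{14}\sqrt p\,W\le t^{O(1)}\sqrt k\,n^{1-\sigma/2}.$$
Discard the restriction if it has fewer than $k$ live variables, which has probability at most $e^{-k/4}$. Otherwise, query all but $k$ of the live variables. For each resulting subcube and each cell, form a new piece by intersecting with the old set and substituting the predictions.

The total volume is $\exp(t^{O(1)})$. The added expected error is at most $\exp(t^K)(2^{-t'}+e^{-k/4})\le2^{-t}$.

In a new circuit, at most $k\Delta$ wires leave variables, and at most $R$ wires leave the unpredicted bottom gates. Every other non-output gate receives one of these wires and feeds only the output. So the circuit has at most
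$$2(k\Delta+R)\le t^{O(1)}kn^{1-\sigma/2}\le n^{1-3\gamma}$$
wires. The set of the piece is defined by at most $\Delta+(t')^4\le n^{1-3\gamma}$ halfspaces, as required.

**The case $d=2$.** We may assume $\varepsilon\ge1$. Put $\sigma=3/2-\varepsilon$ and $\kappa=\lceil12/\sigma\rceil$, and assume $\gamma\le1/(4\kappa)$. Call a bottom gate *large* if its fan-in is at least $n^{1-\sigma/2}$, and *small* otherwise. There are at most $n^{3/2-\sigma/2}$ large gates. Apply Lemma 4.2 to them with unit costs and $p=4k/n$. In each cell, at most $2t^{14}\sqrt k\,n^{1-\sigma/2}$ of them are unpredicted.

Call a set of $\kappa$ variables *bad* if it lies in the support of a small gate. The expected number of bad subsets of $I$ is at most $n^{5/2}(4kn^{-\sigma/2})^\kappa\le1/2$. Disjoint sets are contained in $I$ independently. Hence $I$ contains $\lceil k/\kappa\rceil$ disjoint bad sets with probability at most $2^{-k/\kappa}$. Discard the restriction if this happens or if $|I|<2k$. The latter has probability at most $e^{-k/2}$.

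For any other restriction, a maximal disjoint family of bad subsets of $I$ covers fewer than $k$ variables. Keep $k$ live variables outside this family, and query the rest. Each small gate now depends on fewer than $\kappa$ variables. After merging gates that compute the same function, only $O(k^\kappa)=O(n^{1/4})$ small gates remain.

Form one piece for each resulting subcube and each cell. Its circuit has
$$O\big(k\,(t^{14}\sqrt k\,n^{1-\sigma/2}+n^{1/4})\big)\le n^{1-3\gamma}$$
wires. The volume is at most $\exp(t^7)$, and the expected error is $2^{-\Omega(t)}$. ∎

## 5 Proof of the main structural lemma

**Proof overview.** We first count the $D$-dimensional faces of a cube that a subspace of codimension $D$ can meet. Grouping variables into random blocks turns this count into Lemma 4.1. Lemma 4.2 then follows by repeatedly locating the input in a low-dimensional subspace spanned by the weight vectors of sampled gates.

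### 5.1 Faces of the cube that meet a subspace

For $D=1$, the next lemma is, up to a constant factor, O'Neil's bound on the number of edges cut by a hyperplane [O'N71].

**Lemma 5.1.** *Let $1\le D\le M$ and $z_1,\dots,z_M\in\mathbb R^D$. Choose a uniform $D$-element set $J\subseteq[M]$ and uniform signs $s_j$. The probability that $(z_j)_{j\in J}$ is a basis and*
$$\sum_{j\notin J}s_jz_j\in\Big\{\sum_{j\in J}a_jz_j:\ |a_j|<1\text{ for all }j\in J\Big\}$$
*is at most $(eD/M)^{D/2}$.*

*Proof.* Assume $M>D$, since otherwise the bound is trivial. The set $J$ and the signs outside it select a uniform $D$-dimensional face of $[-1,1]^M$. The event says that $\Lambda=\{a:\sum_ja_jz_j=0\}$ meets the relative interior of this face transversally. Such intersections persist under small perturbations, so we may replace $\Lambda$ by a generic affine subspace of codimension $D$.

If $\Pi=\Lambda\cap[-1,1]^M$ is empty, we are done. Otherwise it is a simple polytope of dimension $r=M-D$. Its vertices correspond to the $D$-dimensional faces that meet $\Lambda$. Its facets are the nonempty sets $\Pi_j^\pm=\Pi\cap\{a_j=\pm1\}$.

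For a simple polytope $\Pi$, let $H_\Pi(y)=\sum_G(y-1)^{\dim G}$, where $G$ ranges over its nonempty faces. Put $H_\emptyset=0$. Order the vertices by any generic linear functional, and group faces by their highest vertex. This gives
$$H_\Pi(y)=\sum_vy^{\mathrm{down}(v)},$$
where $\mathrm{down}(v)$ counts the edges going down from $v$. Write $H=H_\Pi$. Then $H(0)=1$, and $H(1)$ is the number of vertices. Reversing the functional gives $H(y)=y^rH(1/y)$.

A face $G$ lies in exactly $r-\dim G$ facets. Therefore
$$\sum_j\big(H_{\Pi_j^+}+H_{\Pi_j^-}\big)=rH+(1-y)H'.\tag{4}$$
Take a generic functional close to $a_j$. At a vertex of $\Pi_j^-$, the one edge that leaves this facet goes up. At a vertex of $\Pi_j^+$, it goes down. The two facets are disjoint, so $H\ge H_{\Pi_j^-}+yH_{\Pi_j^+}$ for $y\ge0$. The same inequality holds with the two signs exchanged.

Add these $2M$ inequalities and use (4):
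$$2MH\ge(1+y)\big(rH+(1-y)H'\big).$$
For $0\le y<1$, this says $H'/H\le M/(1+y)+D/(1-y)$. Integrating gives
$$H(y)\le(1+y)^M(1-y)^{-D}.$$

The coefficients of $H$ are nonnegative and symmetric, so $H(1)\le y^{-r/2}H(y)$ for $y>0$. Take $y=e^{-\lambda}$ with $\lambda=2\sqrt{D/M}$. Then
$$H(1)\le\frac{(2\cosh(\lambda/2))^M}{(2\sinh(\lambda/2))^D}\le2^Me^{M\lambda^2/8}\lambda^{-D}=2^{M-D}(eM/D)^{D/2}.$$
The cube has $2^{M-D}\binom MD\ge2^{M-D}(M/D)^D$ faces of dimension $D$, and the lemma follows. ∎

### 5.2 Joint anticoncentration

*Proof of Lemma 4.1.* We take $C_0=6000$, and so may assume $p\le1/8$. Put $v_i=(w_i^1,\dots,w_i^D)\in\mathbb R^D$, and consider the ellipsoid
$$E_I=\Big\{\sum_{i\in I}a_iv_i:\|a\|\le1\Big\}.$$
Suppose $\delta_r>0$. Take $a$ to be the normalized component of $w_I^r$ orthogonal to the other vectors $w_I^s$. This shows that $\delta_re_r\in E_I$, where $e_r$ is the $r$-th unit vector. So the event in the lemma implies that $E_I$ has full dimension and that $(L_r(x))_r\in T'E_I$, where $T'=DT$.

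Let $X=\sum_{i\notin I}x_iv_i$. Put $q(I)=\sup_u\Pr[X\in u+T'E_I\mid I]$ if $E_I$ has full dimension, and $q(I)=0$ otherwise. After conditioning on $x_I$, it suffices to bound $\mathbb E\,q(I)$.

**Random blocks.** Let $M=\lceil D/(8p)\rceil$. Independently place each variable in one of the blocks $B_1,\dots,B_M$, with probability $p/D$ for each block, or in no block. We may take $I=B_1\cup\dots\cup B_D$. Given $I$, each variable outside $I$ belongs to a later block with probability
$$\lambda=\frac{(M-D)p}{D(1-p)}\le\frac14.$$

Using fresh uniform signs $s_i$, define
$$z_j=2\sum_{i\in B_j}s_iv_i,\qquad Y=\sum_{j>D}z_j,\qquad Z=\Big\{\sum_{j\le D}a_jz_j:|a_j|<1\Big\}.$$
Write $\det z=\det(z_1,\dots,z_D)$. The joint law of $z_1,\dots,z_M$ is invariant under permutations and sign changes. So Lemma 5.1 gives
$$\Pr[\det z\ne0,\ Y\in Z]\le(8ep)^{D/2}.\tag{5}$$

Now fix $I$ with $E_I$ of full dimension. Then $Y$ is independent of $z_1,\dots,z_D$. Change coordinates so that $\sum_{i\in I}v_iv_i^{\mathsf T}$ is the identity. This makes $E_I$ the unit ball.

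**Fourier comparison.** Fix $z_1,\dots,z_D$ with $\det z\ne0$, and define
$$\psi\Big(\sum_{j\le D}a_jz_j\Big)=\prod_{j\le D}\max\{0,1-|a_j|\}.$$
This function is at most $1_Z$, has integral $|\det z|$, and has a nonnegative integrable Fourier transform. The characteristic functions of $X$ and $Y$ are
$$\prod_{i\notin I}\cos\langle v_i,\xi\rangle\qquad\text{and}\qquad\prod_{i\notin I}\big(1-\lambda+\lambda\cos2\langle v_i,\xi\rangle\big).$$
Since $\lambda\le1/4$, we have $|\cos\theta|\le1-\frac12\sin^2\theta\le1-\lambda+\lambda\cos2\theta$. Fourier inversion therefore gives, for every $u$,
$$\mathbb E\,\psi(X-u)\le\mathbb E\,\psi(Y)\le\Pr[Y\in Z].$$

Put $\varrho=\sum_{j\le D}\|z_j\|$, so that $\psi$ is supported in the ball of radius $\varrho$. Integrate the last inequality over $u$ in a ball of radius $T'+\varrho$. Whenever $X$ lies in the concentric ball of radius $T'$, the integral of $\psi(X-u)$ equals $|\det z|$. Hence
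$$q(I)\,|\det z|\le\big(2T'(1+\varrho)\big)^D\Pr[Y\in Z].\tag{6}$$

**The determinant.** We now average over $z_1,\dots,z_D$, with $I$ still fixed. A given $D$-element subset of $I$ has one element in each block with probability $D!/D^D$. Orthogonality of the sign monomials and the Cauchy–Binet formula give
$$\mathbb E(\det z)^2=4^DD!/D^D\ge1.$$
By Khintchine's inequality, each coordinate of each $z_j$ has $L^{4D}$ norm at most $4\sqrt D$. So $\mathbb E(1+\varrho)^{4D}\le(5D^{5/2})^{4D}$. Since $|\det z|\le\varrho^D$, Cauchy–Schwarz gives
$$1\le\mathbb E\frac{|\det z|}{(1+\varrho)^D}\cdot\mathbb E\big[|\det z|^3(1+\varrho)^D\big]\le(625D^{10})^D\,\mathbb E\frac{|\det z|}{(1+\varrho)^D}.$$

Combining this with (6) yields
$$q(I)\le(1250\,T'D^{10})^D\Pr[\det z\ne0,\ Y\in Z\mid I].$$
Average over $I$ and apply (5). Since $T'=DT$ and $1250\sqrt{8e}<6000$, the lemma follows. ∎

### 5.3 Constructing the cells

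*Proof of Lemma 4.2.* Note that $m\le2^t$. Set
$$D=2t,\qquad T=t^2,\qquad R_0=2C_0TD^{11}\sqrt p\,W,\qquad R=t^{14}\sqrt p\,W.$$
For large $t$ we have $R\ge2^{12}R_0$. We refer to the $h_j$ as gates. The span of a set of gates means the span of their vectors $w_I^h$.

For a subspace $V\subseteq\mathbb R^I$, let $\delta_h(V)$ be the distance from $w_I^h$ to $V$. Say that $h$ is *close to $V$ at $x$* if $\delta_h(V)>0$ and $|L_h(x)|\le2T\delta_h(V)$. A gate that is close to $V$ is also close to every subspace of $V$.

**Typical and accurate points.** An ordered $D$-tuple of gates is *critical* at $x$ if each member is close to the span of the others. The cost of a tuple is the product of the costs of its members. By Lemma 4.1, the expected total cost of the critical tuples is at most $R_0^D$. Given $\rho$, call $x$ *typical* if this total is at most $(2R_0)^D$. By Markov's inequality, $x$ is typical with probability at least $1-2^{-2t}$ over $\rho$ and $x$.

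Let $L_h^V(x)$ be the value of $L_h$ after $x_I$ is replaced by its orthogonal projection on $V$. Call $x$ *accurate* if
$$|L_h(x)-L_h^V(x)|\le T\delta_h(V)$$
for every gate $h$ and every $V$ spanned by at most $32t^2$ gates. The difference on the left is a linear form in $x_I$ of norm $\delta_h(V)$. There are $2^{O(t^3)}$ pairs $(h,V)$, and each fails with probability at most $2e^{-t^4/2}$. So $x$ is accurate with probability at least $1-2^{-2t}$.

For the construction, fix $\rho$.

**Claim 5.2.** *Let $U$ be a set of gates of total cost $\omega>R$, and let $A$ be a subset of the subcube of $\rho$. There is a subspace $V$, spanned by at most $32t^2$ gates, with the following property. At all but a $2^{-2t}$ fraction of the typical points of $A$, the gates of $U$ that are close to $V$ have total cost at most $\omega/2$.*

*Proof of the claim.* Fix a typical $x$. Sample $s=8D$ gates independently from $U$, with probabilities proportional to their costs. The probability that some $D$ of the samples form a critical tuple is at most $2^s(2R_0/\omega)^D\le1/8$.

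If there is no such tuple, then fewer than $D$ samples are close to the span of all the other samples. By symmetry, the last sample is close to the span of the first $s-1$ with probability at most $1/8+D/s=1/4$. By Markov's inequality, with probability at least $1/2$, the gates of $U$ close to that span have total cost at most $\omega/2$.

Let $V$ be the span of $2t$ independent groups of $s-1$ samples. It has the desired property at $x$ with probability at least $1-2^{-2t}$. Averaging over the typical points of $A$ gives a fixed choice of $V$. ∎

**The tree of cells.** Each node of the tree has a set $A$ and a set $U$ of unpredicted gates. At the root, $A$ is the subcube of $\rho$ and $U$ contains all the gates. If $U$ has cost at most $R$, the node is a leaf, and $A$ is one of our cells.

Otherwise, take $V$ from Claim 5.2, and let $r=\dim V\le32t^2$. The functions $L_h^V\pm T\delta_h(V)$, for $h\in U$, are affine functions of the projection of $x_I$ on $V$. The zero sets of the nonconstant ones are at most $2m$ hyperplanes in $V$. Choose a simplex in $V$ that contains all the projections. The hyperplanes subdivide it into a polytopal complex with at most $(2m+r+1)^r$ vertices. Triangulate this complex without adding vertices, for example by a pulling triangulation.

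The relative interiors of the simplices of all dimensions partition the large simplex. There are $\exp(O(t^5))$ of them. Each is defined by at most $2r+2$ linear inequalities. On each, every function $L_h^V\pm T\delta_h(V)$ is everywhere positive, everywhere negative or everywhere zero. Split $A$ into children according to which relative interior contains the projection of $x_I$.

A child inherits the earlier predictions. It also predicts $\mathrm{sgn}(L_h^V)$ for each $h\in U$ with $\delta_h(V)=0$ or $|L_h^V|>T\delta_h(V)$. Discard the child if the gates that remain unpredicted have more than half the cost of $U$.

Costs are integers with total at most $2^t$, so the tree has depth at most $t+1$. It therefore has at most $\exp(O(t^6))\le\exp(t^7)$ leaves. Each leaf is defined by $O(t^3)\le t^4$ halfspaces. This proves items 1 and 2.

At an accurate point, every prediction is correct, and every gate that a child leaves unpredicted is close to the subspace $V$ used to create that child. So a typical and accurate point can enter a discarded child only if it is one of the exceptional points in Claim 5.2. The nodes at each level are disjoint, so these points have relative measure at most $2^{-2t}$ per level. The total failure probability is at most $(t+3)2^{-2t}\le2^{-t}$. This proves item 3. ∎
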